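\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{claim*}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\wh}{\widehat}

\title{A converse theorem for canonical $q$-deformations of connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P.~Scholze predicted that Gauss--Manin connections have canonical $q$-deformations, that is, integral forms of the $q$-connection $q^{\nabla}$ which do not depend on coordinates. Such a deformation can be built from a Hodge filtration and a Frobenius structure. In this paper, we prove the converse. A logarithmic connection of rank $<p$ on a smooth projective scheme over $W(k)$, $k$ finite, with nilpotent residues and stable reduction, has a canonical $q$-deformation if and only if it has a Frobenius structure in the sense of Fontaine--Faltings, of some period, modulo every power of $p$. For opers we obtain a Frobenius structure in characteristic zero. Over a number field, this determines the semisimple connections with nilpotent residues which have a canonical $q$-deformation.
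\end{abstract}

\section{Introduction}

Let $k$ be a finite field of odd characteristic $p$, let $W=W(k)$, and let $K=W[1/p]$. In~\cite{Dw}, Dwork studied the Frobenius structure of the differential equation of the Legendre family. Faltings~\cite{Fa} gave the general integral form of such a structure. To a connection $V$ with a filtration satisfying Griffiths transversality one attaches a new connection $\Phi(V)$, the Frobenius pull-back of $\sum p^{-j}\Fil^jV$. A Fontaine--Faltings module is a filtered connection with an isomorphism $\Phi(V)\cong V$. More generally, $V$ is called \emph{periodic} if it returns to itself after finitely many such steps. Periodic connections over $W$ or $W/p^m$ give crystalline local systems on the generic fiber~\cite{Fa,LSZ,LYZ}, and periodicity at almost all primes has been proposed as a criterion for geometric origin~\cite{KS}.

Scholze~\cite{Sch} predicted a different structure on Gauss--Manin connections, a canonical $q$-deformation. Its $p$-adic form was constructed by Bhatt and Scholze~\cite{BS}. With rational coefficients there is nothing to construct: in a coordinate $x$, Taylor's formula turns any connection into the $q$-connection $q^{\nabla(x\,d/dx)}$ on $V[1/p][[q-1]]$. The content of the prediction is that this $q$-connection preserves an \emph{integral} lattice which reduces to $V$ at $q=1$ and is independent of $x$. We take this property as the definition of a canonical $q$-deformation (Definition~\ref{def:can}). The definition involves no filtration and no Frobenius map on $V$.

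Shirai~\cite{Sh} obtained canonical $q$-deformations from Frobenius structures by Tsuji's theory~\cite{Ts}. For the Legendre family, he identified them with the $q$-hypergeometric equation on the formal disc and on the unit root part, and he found that the latter also has an arithmetic action $q\mapsto q^l$. Further explicit $q$-deformations of Picard--Fuchs equations are given in~\cite{GW}. These works leave open a basic question: \emph{which differential equations have a canonical $q$-deformation?}

We answer this question for logarithmic connections of rank $<p$ on smooth projective $W$-schemes, with nilpotent residues and stable reduction:
\[
V\text{ has a canonical $q$-deformation}\iff V\text{ is periodic modulo $p^m$ for every $m$.}
\]
Thus the integrality of $q^\nabla$ alone produces a Hodge filtration, a Frobenius structure modulo each $p^m$, and crystalline local systems. The words ``modulo $p^m$'' cannot be removed in general, but they can be removed for opers. For an irreducible connection over a number field, the conditions on rank and stability hold at almost all primes, and we obtain a global criterion. The result is an analogue of Simpson's theorem that the fixed points of the $\mathbb C^\times$-action are the variations of Hodge structure~\cite{Si}, with the action $q\mapsto q^l$ in the role of $\mathbb C^\times$.

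The implication from right to left adapts the method of Wach~\cite{Wa} and Tsuji~\cite{Ts}. See~\cite{Ab,IKY,TVX} for prismatic forms of their theory. In those results a Frobenius structure is given on both sides. The implication from left to right is, as far as we know, new. We show that a canonical $q$-deformation is stable under $q\mapsto q^l$ after rescaling. We use this action to modify it along $q=\zeta_p$, and then descend it along Frobenius. The result is a canonical $q$-deformation of a filtered connection $V_1$ with $\Phi(V_1)=V$, so the process can be repeated indefinitely.

Several ingredients have earlier models. The change of coordinates in \S\ref{sec:q} is that of~\cite{BS,Ch}. Descent in the coordinates is the $q$-Cartier descent of~\cite{MT,GLQ}, and descent in $q$ is suggested by~\cite[\S3.6]{BL}. The argument of \S\ref{sec:root} follows ideas which Shimizu~\cite{Shi} and Petrov~\cite{Pe} applied to $p$-adic local systems. The uniqueness and finiteness arguments of \S\ref{sec:back} are of the kind used in~\cite{LS,LSZ,EG}.

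In \S\ref{sec:q} and \S\ref{sec:back}, we define the two sides of the equivalence. The main theorems are in \S\ref{sec:main}. In \S\ref{sec:chain}, we construct $q$-deformations. In \S\ref{sec:descent} and \S\ref{sec:root}, we prepare the converse, and in \S\ref{sec:I} and \S\ref{sec:II} we prove it. In \S\ref{sec:further}, we give an application to prismatic crystals and an example.

\begin{rem}
We do not treat rank $\geq p$, and we do not prove that a connection with a canonical $q$-deformation is of geometric origin.
\end{rem}

\textbf{Notation.}
Put $\mu=q-1$, $R=W[[\mu]]$, $t=\log q$ and $[n]=(q^n-1)/(q-1)$. For a $p$-torsion free $W$-module $M$, put $M_\Q=M[1/p][[\mu]]$. Let $X$ be a smooth projective $W$-scheme with geometrically connected fibers of dimension $d\ge1$ and a fixed polarization. Let $Z\subset X$ be a relative simple normal crossings divisor, possibly empty, and put $X_m=X\otimes W/p^m$. A \emph{connection} is a vector bundle with an integrable connection having logarithmic poles along $Z$. We identify connections on $X$ with those on its $p$-adic completion. For a connection on $X_k$, \emph{(semi)stable} refers to slopes of $\nabla$-stable subsheaves over $\overline k$.

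\section{\texorpdfstring{$q$}{q}-connection}\label{sec:q}

A \emph{chart} is a non-empty affine open $\mathrm{Spf}\,A$ of the completion of $X$, together with \'etale coordinates $x=(x_1,\dots,x_d)$ in which $Z$ is given by $x_1\cdots x_d=0$. Some $x_i$ may be units. Put $S=A[[\mu]]$ and $\partial_i=x_i\partial/\partial x_i$. Let $\varphi$ be the Frobenius lift of $S$ with $\varphi(x_i)=x_i^p$ and $\varphi(q)=q^p$. It preserves $A$. For $1\le i\le d$, let $\gamma_i=q^{\partial_i}$ be the automorphism $x_i\mapsto qx_i$ of $S$.

Let $\Gamma\subset\Z_p^\times$ be the group generated by $1+p$ and the torsion subgroup $\Delta$. An element $l\in\Gamma$ acts $A$-linearly on $S$ by $\sigma_l(q)=q^l$. Put $\gamma_0=\sigma_{1+p}$. All these automorphisms commute with $\varphi$, are trivial modulo $\mu$, and satisfy
\begin{equation}\label{rel}
\gamma_i\gamma_j=\gamma_j\gamma_i,\qquad \sigma_l\gamma_i\sigma_l^{-1}=\gamma_i^{\,l}\qquad(1\le i,j\le d).
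\end{equation}
For a connection $V$ over $A$, put $\nabla_i=\nabla(\partial_i)$. We let $\gamma_i$ act on $V_\Q$ by $q^{\nabla_i}$, and $\Gamma$ through $q$. We call $V$ \emph{quasi-nilpotent} if each $\nabla_i^p-\nabla_i$ is nilpotent modulo $p$.

\begin{defi}
A \emph{lattice} for $V$ is an $S$-submodule $N=gV[[\mu]]$ of $V_\Q$ with $g\in1+\mu\End(V)_\Q$. It is \emph{constant modulo $\mu^{p-1}$} if one can take $g\equiv1 \bmod \mu^{p-1}$. It is a \emph{$\Gamma$-lattice} if it is stable under $\Gamma$ and $\gamma_1,\dots,\gamma_d$.
\end{defi}

On a lattice stable under $\gamma_i$ we have the operator $\theta_i=(\gamma_i-1)/\mu$, which lifts $\nabla_i$.

\begin{lemm}\label{lem:gamma}
Let $N$ be a finite projective $S$-module with a semilinear $\Gamma$-action which is trivial on $V=N/\mu$. There is a unique $\Gamma$-equivariant isomorphism $N\otimes_SA_\Q\cong V_\Q$ lifting the identity, and $N$ is then constant modulo $\mu^{p-1}$. If $N$ also has semilinear operators $\gamma_i$, trivial modulo $\mu$ and satisfying~\eqref{rel}, then $V$ is a connection and $N$ is a $\Gamma$-lattice for it.
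\end{lemm}

\begin{proof}
The $A$-linear operator $\gamma_0$ acts on $\mu^jN/\mu^{j+1}N$ by $(1+p)^j$. Hence its invariants in $N\otimes A_\Q$ map isomorphically to $V[1/p]$, and $\Delta$ fixes them. By averaging, choose a $\Delta$-invariant $A$-linear section $V\to N$. Its image lies in $V[1/p][[t^{p-1}]]$, which gives the constancy. Finally $t^{-1}\log\gamma_i$ commutes with $\Gamma$, so it preserves $V[1/p]$, where it equals $\theta_i\bmod\mu$.
\end{proof}

\begin{lemm}\label{lem:nil}
If $N$ is a $\Gamma$-lattice for $V$, then $\prod_{a=0}^{p-1}(\theta_i-[a])$ is nilpotent on $N/[p]$. In particular $V$ is quasi-nilpotent.
\end{lemm}

\begin{proof}
The operators $\gamma_0$ and $\gamma_i^p$ are linear over the domain $S/[p]=A[\zeta_p]$. By~\eqref{rel}, the eigenvalues of $\gamma_i^p$ are permuted by $\eta\mapsto\eta^{1+p}$, so they are roots of unity. On $N/[p]$ we have $\gamma_i^p-1=\mu^p\prod_a(\theta_i-[a])$. Thus $(\eta-1)/(\zeta_p-1)^p$ is integral for each eigenvalue $\eta$, which forces $\eta=1$. Reduction modulo $(p,\mu)$ gives the last claim.
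\end{proof}

Next we compare two charts $x,y$, restricted to their intersection $\mathrm{Spf}\,A$. The case $x=y$ is allowed. Adjoin to $A\otimes_WA$ the units $1+\xi_i=(1\otimes x_i)/(x_i\otimes1)$, localize around the diagonal so that $\xi_1,\dots,\xi_d$ generate its ideal, and complete $p$-adically. Call this ring $P$, and give it the Frobenius lift $\varphi_x\otimes\varphi_y$. Let $D$ be the completed divided power envelope of the diagonal, with its closed divided power filtration $\Fil^jD$. Let
\[
B=P[[\mu]]\left\{\varphi(\xi_1)/[p],\dots,\varphi(\xi_d)/[p]\right\}^{\wedge}_{(p,\mu)}
\]
be the $q$-divided power envelope; the braces denote adjunction in $\delta$-rings. We use the following facts from~\cite[Corollary 2.39, Proposition 3.13, Lemma 16.10]{BS}: $B$ is flat over $R$, its formation commutes with base change, and $P\{\varphi(\xi_i)/p\}^\wedge_p=D$. The automorphisms of the two factors are written $\gamma_i^x$ and $\gamma_i^y$.

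\begin{lemm}\label{lem:B}
\begin{enumerate}[(i)]
\item There is an embedding $B\subset D_\Q$ compatible with $\varphi,\Gamma,\gamma_i^x,\gamma_i^y$. For every $s$, the ring $B/\mu^s$ embeds in $D_\Q/\mu^s$ and is commensurable with $D[\mu]/\mu^s$. The two are equal for $s\le p-1$.
\item If $j\le p-1$ and $b\in B$ is congruent modulo $\mu^{p-1}$ to an element of $\Fil^jD$, then $\varphi(b)\in[p]^jB$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) If $R_1$ is a $\delta$-$R$-algebra, finite free over $W$, with $[p]\in pR_1^\times$, then $B\otimes_RR_1=D\otimes_WR_1$. This applies to $R/\mu^{p-1}$. It also applies to $\bigoplus_{n<s}W(t/p)^n/n!\subset K[t]/t^s$, which contains $R/\mu^s$ with finite index. The limit over $s$ gives the embedding. The automorphisms commute with $\varphi$ and preserve the ideals $([p])$ and $([p],\varphi(\xi_1),\dots,\varphi(\xi_d))$ of $P[[\mu]]$, so they act on $B$. They are compatible with the embedding because $P[1/p][\mu]$ is dense in $D_\Q/\mu^s$.

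(ii) The closed ideals $I_j=\varphi^{-1}([p]^jB)$ satisfy $I_iI_j\subset I_{i+j}$, and $\mu,\xi_i\in I_1$. Let $\varphi(b)=[p]c$. Since $[p]\equiv\mu^{p-1}\bmod p$, the element $\beta(b)=(b^p-\mu^{p-1}c)/p$ lies in $B$. We have
\[
p\varphi(\beta(b))=[p]^pc^p-\mu^{p-1}[p]^{p-1}\varphi(c),
\]
so $\beta(b)\in I_{p-1}$ by flatness. Modulo $\mu^{p-1}$, the iterate $\beta^\nu(\xi_i)$ is a unit multiple of $\xi_i^{[p^\nu]}$. Hence every divided monomial $\xi^{[n]}$ has a lift in $I_{\min(|n|,p-1)}$. As $\mu^{p-1}\in I_{p-1}$, the claim follows.
\end{proof}

For quasi-nilpotent $V$ we have the Taylor isomorphism
\[
\varepsilon\colon V\otimes_{A,\mathrm{pr}_2}D\to V\otimes_{A,\mathrm{pr}_1}D,\qquad v\mapsto\sum_n\nabla^{(n)}(v)\otimes\xi^{[n]},\qquad \nabla^{(n)}=\prod_i\prod_{0\le a<n_i}(\nabla_i-a).
\]

\begin{defi}\label{def:can}
Lattices $N_x,N_y$ on charts $x,y$ are \emph{compatible} if $\varepsilon(N_y\otimes B)=N_x\otimes B$. Fix a finite covering of $X$ by charts. A \emph{canonical $q$-deformation} of a quasi-nilpotent connection $V$ on $X$ is a family $N=(N_x)$ of lattices on these charts which is compatible for every ordered pair $(x,y)$.
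\end{defi}

\begin{lemm}\label{lem:poinc}
Let $V$ be quasi-nilpotent.
\begin{enumerate}[(i)]
\item If $N_x,N_y$ are compatible, then $N_y$ is determined by $N_x$ and is stable under the $\gamma_i^y$. It is $\Gamma$-stable if $N_x$ is.
\item If $N_x$ is stable under the $\gamma_i^x$, then a compatible $N_y$ exists, and $N_y/[p]^n$ is the module of $\gamma^x_1,\dots,\gamma^x_d$-invariants of $(N_x\otimes B)/[p]^n$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Since $D/\mathrm{pr}_2(A)$ is $p$-torsion free, $N_y=\varepsilon^{-1}(N_x\otimes B)\cap V_\Q$. The $\gamma_i^y$ act on $N_x\otimes B$ through $B$.

(ii) Consider the Koszul complex of the operators $(\gamma_i^x-1)/\mu$ on $N_x\otimes B$. Modulo $\mu$ it is a resolution of $\varepsilon(V)$, by the divided power Poincar\'e lemma. Its terms are $\mu$-complete and $\mu$-torsion free, so it is a resolution of a finite projective $S$-module lifting $V$. This module consists of horizontal elements, so it lies in $\varepsilon(V_\Q)$, and it generates $N_x\otimes B$. It is the required $N_y$. The terms are $[p]$-torsion free, so the resolution stays exact modulo $[p]^n$, where $\mu$ is still a non-zero-divisor.
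\end{proof}

Thus a canonical $q$-deformation is, on each chart, an integral $q$-connection deforming $V$.

\section{Background}\label{sec:back}

A \emph{filtered connection} on $X$ or $X_m$ is a connection with subbundles $V=\Fil^0\supset\dots\supset\Fil^{p-1}=0$ satisfying Griffiths transversality. We recall the functor $\Phi$ from~\cite[II]{Fa}; see also~\cite{LSZ} and, for logarithmic poles, \cite{LSYZ,LYZ}. Let $\widetilde V$ be the quotient of $\bigoplus_j\Fil^j$ by the relations $v_{j-1}=pv_j$ $(v\in\Fil^j)$, where the subscript indicates the summand. Over $W$ it is $\sum p^{-j}\Fil^j$. It carries operators ``$p^{|n|}\nabla^{(n)}/n!$'', defined by
\begin{equation}\label{divided}
v_j\longmapsto\frac{p^{\max(|n|-j,0)}}{n!}\,\bigl(\nabla^{(n)}v\bigr)_{\max(j-|n|,0)}.
\end{equation}
On a chart, $\Phi(V)=\varphi^*\widetilde V$. Its connection and its gluing maps are given by the chain rule and Taylor's formula, which involve only the operators~\eqref{divided}. The functor $\Phi$ commutes with reduction modulo $p^m$, and a shift of the filtration does not change the isomorphism class of $\Phi(V)$. Over $W$, $\Phi(V)[1/p]$ is the usual Frobenius pull-back $F^*V[1/p]$; for quasi-nilpotent $V$ its Taylor isomorphism is $\varphi^*\varepsilon$. Modulo $p$, $\widetilde V$ is the graded Higgs bundle $(\gr V_k,\vartheta)$, and the operators~\eqref{divided} are polynomials in $\vartheta$. The connection $\Phi(V)$ is quasi-nilpotent.

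\begin{defi}
A \emph{Frobenius chain} for a connection $V=V_0$ is a sequence of filtered connections $V_1,V_2,\dots$ with isomorphisms $\Phi(V_{n+1})\cong V_n$. We call $V$ \emph{periodic} if it has a Frobenius chain with $V_f\cong V$ for some $f\ge1$. A connection on $X$ is \emph{pro-periodic} if its restriction to every $X_m$ is periodic.
\end{defi}

If $V$ is periodic, then $V_1\oplus\dots\oplus V_f$ is a Fontaine--Faltings module having $V$ as a summand. Below, (semi)stability of $\gr V_k$ is tested on graded $\vartheta$-stable subsheaves over $\overline k$. If $\gr V_k$ is stable, its degrees form an interval, which we normalize to start at $0$.

\begin{lemm}\label{lem:stable}
Let $V$ be a filtered connection on $X_m$.
\begin{enumerate}[(i)]
\item If $\Phi(V)_k$ is (semi)stable, then so are $\gr V_k$ and $V_k$.
\item The underlying connection has at most one normalized filtration with $\gr V_k$ stable.
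\item There are only finitely many $V$ with a given Hilbert polynomial and $\gr V_k$ semistable.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) For a graded $\vartheta$-stable subsheaf $G$, the local sheaves $\varphi^*G$ glue to a horizontal subsheaf of $\Phi(V)_k$. It is an extension of the $F^*G^j$, so its degree is $p\deg G$. A horizontal subsheaf of $V_k$ gives such a $G$ with the same rank and degree.

(ii) Given two such filtrations, let $a$ be maximal with $\Fil^j\subset\Fil'^{\,j+a}$ for all $j$. The identity induces a non-zero Higgs map $\gr V\to\gr'V$ of degree $a$. Dividing it by a power of $p$, we get a non-zero map modulo $p$, which is an isomorphism by stability. Hence $a=0$ and the ranks agree, so $\Fil=\Fil'$.

(iii) The Harder--Narasimhan filtration of the bundle $\gr V_k$ is graded, so no proper step is $\vartheta$-stable. This bounds the differences of its consecutive slopes. Torsion free sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded family~\cite{La}. As $k$ is finite, there are finitely many bundles $\gr V_k$. The gradings, extensions, connections and liftings to $X_m$ then range over finite sets.
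\end{proof}

\begin{prop}\label{prop:chain}
Let $V$ be a connection on $X$ with nilpotent residues. If $V_k$ is semistable and $V$ is pro-periodic, then $V$ has a Frobenius chain. If $V_k$ is stable and $V$ has a Frobenius chain, then $V$ is pro-periodic and has a unique normalized filtration with $\gr V_k$ stable.
\end{prop}

\begin{proof}
The rational Chern classes of $V_K$ vanish in cohomology~\cite[Appendix B]{EV}. In a chain we have $\mathrm{ch}_i(V_{n,k})=p^i\mathrm{ch}_i(V_{n+1,k})$, so all terms have the Hilbert polynomial of a trivial bundle.

For the first claim, consider chains of length $m$ for $V|_{X_m}$. By Lemma~\ref{lem:stable}, their isomorphism classes form a finite non-empty set. An element of the inverse limit over $m$ gives a chain on $X$.

For the second, fix $m$. By Lemma~\ref{lem:stable}, $V_n\cong V_{n+f}$ on $X_m$ for some $n,f\geq1$, and the connection $V_{i+1}|_{X_m}$ determines its filtration and hence $V_i|_{X_m}$. Thus $V_0\cong V_f$ on $X_m$, and $V|_{X_m}$ is periodic. The filtrations so obtained on $V|_{X_m}$ are unique, hence compatible as $m$ varies.
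\end{proof}

\section{Main theorems}\label{sec:main}

\begin{theo}\label{Main1}
Let $V$ be a connection on $X$ of rank $r<p$ with nilpotent residues, and assume that $V_k$ is stable. The following are equivalent.
\begin{enumerate}[(i)]
\item $V$ has a canonical $q$-deformation.
\item $V$ has a Frobenius chain.
\item $V$ is pro-periodic.
\end{enumerate}
If they hold, the canonical $q$-deformation is unique up to multiplication by $1+\mu K[[\mu]]$, and $V$ has a unique normalized filtration with $\gr V_k$ stable.
\end{theo}

In particular (i) does not depend on the covering. We call $\gr V_k$ \emph{rigid} if $\mathbb H^1$ vanishes for the Higgs complex
\[
\gr^0\mathcal End^0(V_k)\to\gr^{-1}\mathcal End^0(V_k)\otimes\Omega^1(\log Z)\to\gr^{-2}\mathcal End^0(V_k)\otimes\Omega^2(\log Z)\to\cdots,
\]
where $\mathcal End^0$ denotes the trace free part. This does not require the connection itself to be rigid.

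\begin{theo}\label{Main2}
Let $V$ satisfy the conditions of Theorem~\ref{Main1}. Assume that $\det V$ is the trivial connection and that $\gr V_k$ is rigid. Then $V$ is periodic over $W$. For some $f\geq1$ we have $F^{f*}V[1/p]\cong V[1/p]$, and a suitably scaled canonical $q$-deformation is $\Gamma$-stable and satisfies $\varphi^{f*}N_x[1/[p^f]]=N_x[1/[p^f]]$. Moreover, among pro-periodic connections with trivial determinant, $V$ is determined by $V_k$.
\end{theo}

Let $X$ be a curve with $\deg\Omega^1(\log Z)>0$. An \emph{oper} is a filtered connection with trivial determinant whose graded pieces are line bundles and whose Kodaira--Spencer maps $\gr^j\to\gr^{j-1}\otimes\Omega^1(\log Z)$ are isomorphisms. Opers are the intrinsic form of scalar differential equations. An example with nilpotent residues is the Legendre equation after the substitution $\lambda=z^2$, and one may add an arbitrary accessory parameter to it.

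\begin{cor}\label{cor:oper}
An oper of rank $<p$ with nilpotent residues has a canonical $q$-deformation if and only if it is periodic over $W$. There are only finitely many such opers on $(X,Z)$.
\end{cor}

For the global statement, let $F$ be a number field. Suppose that $X$, $Z$, $V$ and the charts are defined over $\mathcal O=\mathcal O_F[1/n]$, where $n$ is divisible by $2$ and the discriminant. A \emph{canonical $q$-deformation over $\mathcal O[[q-1]]$} is a family of lattices $g_xV[[\mu]]$, with $g_x\in1+\mu\End(V_F)[[\mu]]$ on the chart $x$, which gives a canonical $q$-deformation at every prime of $\mathcal O$.

\begin{theo}\label{Main3}
Assume that $V_F$ has nilpotent residues and is a direct sum of geometrically irreducible connections, of any rank. Then $V$ has a canonical $q$-deformation over $\mathcal O_F[1/n][[q-1]]$ for some $n$ if and only if it is pro-periodic at almost all primes of $F$.
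\end{theo}

\section{\texorpdfstring{$q$}{q}-deformation of a Frobenius chain}\label{sec:chain}

Let $V$ be a filtered connection on a chart, and let $N=gV[[\mu]]$ with $g\equiv1\bmod\mu^{p-1}$. Define
\[
\Psi(N)=\sum_j[p]^{-j}\varphi^*\bigl(g\,\Fil^jV[[\mu]]\bigr)\subset\Phi(V)_\Q .
\]
This does not depend on $g$, because $\varphi(\mu)=\mu[p]$. Put $\rho=[p]/([p]-\mu^{p-1})$. The denominator lies in $pR^\times$, and $\rho\in1+\mu^{p-1}K[[\mu]]$. Choose a splitting $V=\bigoplus V^j$ of the filtration, and let $h$ act by $\rho^{-j}$ on $(\varphi^*V^j)_\Q$. Then
\begin{equation}\label{psi}
\Psi(N)=\varphi^*(g)\,h\,\Phi(V)[[\mu]].
\end{equation}
So $\Psi(N)$ is a lattice for $\Phi(V)$, constant modulo $\mu^{p-1}$. It is $\Gamma$-stable if $N$ is. The leading polar coefficients of $\Psi(N)/\varphi^*N$ along $[p]=0$ recover the filtration from the pair $N,\Psi(N)$.

\begin{lemm}\label{lem:psi}
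Let $V$ be quasi-nilpotent, and let $N_x,N_y$ be constant modulo $\mu^{p-1}$. There is a $B$-linear map $U\colon N_y\otimes B\to N_x\otimes B$ with $U\equiv\varepsilon\bmod\mu^{p-1}$. For any such $U$, the map $\varphi^*U$ carries $\Psi(N_y)\otimes B$ onto $\Psi(N_x)\otimes B$. In particular $\Psi$ preserves compatibility.
\end{lemm}

\begin{proof}
Existence follows from Lemma~\ref{lem:B}~(i) and projectivity. By transversality, the block of $\varepsilon$ from $V^j$ to $V^i$ has coefficients in $\Fil^{j-i}D$. By Lemma~\ref{lem:B}~(ii), the same block of $\varphi^*(g_x^{-1}Ug_y)$ is divisible by $[p]^{j-i}$ when $j>i$. This gives the inclusion. It is an equality because it is so modulo $\mu$.
\end{proof}

\begin{prop}\label{prop:construct}
Let $(V_n)$ be a Frobenius chain on $X$. On each chart, the lattices $\Psi^\nu(V_{n+\nu}[[\mu]])$ stabilize modulo every power of $\mu$ as $\nu\to\infty$. Their limits $N_n$ are $\Gamma$-stable canonical $q$-deformations of the $V_n$, constant modulo $\mu^{p-1}$, and $N_n=\Psi(N_{n+1})$.
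\end{prop}

\begin{proof}
We have $\varphi(t)=pt$ and $\varphi^*\End(V_{n+1})\subset p^{-(p-2)}\End(V_n)$. So for $s\ge p-1$, the operation $\varphi^*$ multiplies the size of the coefficient of $t^s$ by at most $|p|$. Consider the recursion $g_n=\varphi^*(g_{n+1})h_{n+1}$ given by~\eqref{psi}. The coefficient of $t^s$ in $g_n$ is the contracted coefficient of $t^s$ in $g_{n+1}$, plus an expression in the lower coefficients and in $h_{n+1}$. The coefficients of the $h_n$ are bounded independently of $n$. By induction on $s$, the iterates starting from $g_{n+\nu}=1$ converge coefficientwise, and each coefficient of the limit $g_n$ is bounded independently of $n$. This proves everything except compatibility.

Choose $U_n\colon N_{n,y}\otimes B\to N_{n,x}\otimes B$ as in Lemma~\ref{lem:psi}. By that lemma, $\varphi^{n*}U_n$ maps $N_{0,y}\otimes B$ onto $N_{0,x}\otimes B$. Let $\varepsilon_n$ be the Taylor isomorphism of $V_n$. The coefficient of $t^s$ in $U_n-\varepsilon_n$ vanishes for $s<p-1$, and it is bounded independently of $n$ by Lemma~\ref{lem:B}~(i). Hence
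\[
\varphi^{n*}U_n-\varepsilon_0=\varphi^{n*}(U_n-\varepsilon_n)
\]
tends to $0$ coefficientwise. By Lemma~\ref{lem:B}~(i) again, $\varepsilon_0$ identifies the two lattices modulo every $\mu^s$, and therefore identifies them. The same argument applies to each $V_n$.
\end{proof}

\section{\texorpdfstring{$q$}{q}-analogue of Cartier descent}\label{sec:descent}

We work on one chart. Put $A'=\varphi(A)$, $S'=A'[[\mu]]$ and $e=\varphi(\mu)=\mu[p]$. Then
\[
S=\bigoplus_{b\in[0,p-1]^d}x^bS',\qquad S'=\bigoplus_{a=0}^{p-1}q^a\varphi(S),\qquad \varphi(S)=A'[[e]].
\]
We descend along both extensions by the following lemma.

\begin{lemm}\label{lem:descent}
Let $C$ be a noetherian ring, complete for an ideal $\m\ni p$, and let $C'$ be a $C$-algebra with a basis of monomials $y^b$, $b\in[0,p-1]^n$. Let $M$ be a finite projective $C'$-module. Let $\delta_1,\dots,\delta_n$ be commuting additive operators on $C$ and $M$ with $\delta_i(cm)=\alpha_i(c)\delta_i(m)+\delta_i(c)m$, where the $\alpha_i$ are automorphisms of $C$. Assume:
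\begin{enumerate}[(a)]
\item $\alpha_i$ and $\delta_i$ preserve each $\m^j$, and $\delta_i(C)\subset\m$. On $\m^j/\m^{j+1}$, $\alpha_i$ is trivial and $\delta_i$ is nilpotent.
\item $M/\m=C'\otimes_CM_0$ for a $C/\m$-submodule $M_0$, and $\delta_i-b_i$ acts nilpotently on $y^bM_0$.
\end{enumerate}
Then $M^0=\{m\mid\delta_i^\nu m\to0\text{ for all }i\}$ is a finite projective $C$-module lifting $M_0$, and $C'\otimes_CM^0=M$. No non-zero element of $\gr_\m^j(M/M^0)$ is killed by powers of all the $\delta_i$.
\end{lemm}

\begin{proof}
On $\gr^j_\m M=\m^j/\m^{j+1}\otimes M/\m$, the operator $\delta_i$ is $\delta_i\otimes1+1\otimes\delta_i$. So $\delta_i-b_i$ is nilpotent on $\m^j/\m^{j+1}\otimes y^bM_0$. Hence $\delta_i^p-\delta_i$ is topologically nilpotent on $M$, and by lifting idempotents $M^0$ surjects onto $M_0$. By (a), a word in $\alpha_i$ and $\delta_i$ tends to $0$ on $C$ as the number of letters $\delta_i$ grows. The Leibniz rule then shows that $M^0$ is a $C$-module. Lift $M_0$ to a projective $C$-module $M_1$, and lift the identity of $M_0$ to a map $M_1\to M^0$. Then $C'\otimes M_1=M$. An element of $M^0\cap\bigoplus_{b\ne0}y^bM_1$ has zero leading term in every $\gr^j_\m M$. Thus $M^0=M_1$, and the last claim follows as well.
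\end{proof}

\begin{prop}\label{prop:descx}
Let $N$ be a $\Gamma$-lattice for a connection $V$ with nilpotent residues. Put $N'=\{m\in N\mid\theta_i^\nu m\to0\text{ for all }i\}$. Then $N'$ is a finite projective $S'$-module stable under $\Gamma$ and the $\gamma_i$, and $N=S\otimes_{S'}N'$. The $\theta_i$ are nilpotent on $N'/[p]$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:descent} with $C=S'$, $\m=(p,\mu)$ and $\delta_i=\theta_i$. Condition (a) holds because $\theta_i$ is $R$-linear and $\theta_i(S')\subset[p]S'$. By Lemma~\ref{lem:nil}, $V_k$ is the sum of the generalized eigenspaces $V^{(b)}$ of the $\nabla_i$, for $b\in\mathbb F_p^d$. Multiplication by $x_i$ is injective and raises $b_i$ by one. If $b_i\ne0$, then $V^{(b)}\subset x_iV_k$, since the residue is nilpotent. Hence $V^{(b)}=x^bV^{(0)}$, which is (b).

The operator $\sigma_l\theta_i\sigma_l^{-1}$ is $\theta_i$ times a power series in $\mu\theta_i$ over $R$, so $N'$ is $\Gamma$-stable. For $0<a<p$ the operator $\theta_i-[a]$ is invertible on $N'$, so the last claim follows from Lemma~\ref{lem:nil}.
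\end{proof}

\begin{prop}\label{prop:descq}
Let $M$ be a finite projective $S'$-module with semilinear actions of $\Gamma$ and the $\gamma_i$ satisfying~\eqref{rel}. Assume that $\Delta$ is trivial modulo $\mu$ and that $\gamma_0,\dots,\gamma_d$ are trivial modulo $e$. Then $M\cong S'\otimes_{\varphi,S}N_1$, equivariantly, for a $\Gamma$-lattice $N_1$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:descent} with $C=\varphi(S)$, $\m=(p,e)$, $y=q$ and $\delta=(\gamma_0-1)/e$. Under $\varphi\colon S\cong C$, the operator $\delta$ becomes $(\gamma_0-1)/\mu$. We have $\gamma_0(\mu)=\mu(1+q[p])$ and $[p]\equiv p\bmod(p,\mu)^2$. So on the graded ring $\delta$ sends $p^a\mu^b$ to $bp^{a+1}\mu^{b-1}$, and (a) holds.

On $M/\m$ we have $\delta q=q(\delta+1)$, and $\sigma_l\delta\sigma_l^{-1}=l^{-1}\delta$ for $l\in\Delta$. Thus $\psi=\delta^p-\delta$ is $S'$-linear there, and $\sigma_l\psi\sigma_l^{-1}=l^{-1}\psi$. Since $\Delta\ne1$ acts trivially modulo $\mu$, we get $\psi\equiv0\bmod\mu$. Hence $\psi$ is nilpotent. Multiplication by $q$ permutes the generalized eigenspaces of $\delta$ cyclically, which gives (b).

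The module $M^0$ is stable under $\gamma_0=1+e\delta$. It is stable under $\Delta$, because $\sigma_l\delta\sigma_l^{-1}\in C^\times\delta$, so that $\sigma_l(M^0)$ is a $\delta$-stable $C$-module on which $\delta$ is topologically nilpotent.

For $i\ge1$, put $\theta=(\gamma_i-1)/e$. By~\eqref{rel},
\[
\gamma_0\theta\gamma_0^{-1}=\frac{(1+e\theta)^{1+p}-1}{(1+e)^{1+p}-1}=\theta+eQ(\theta),
\]
where the polynomial $Q$ has coefficients in $(p,e)W[[e]]$ because $p$ divides $\binom{1+p}2$. Hence $\delta\theta-\theta\delta=Q(\theta)\gamma_0$. Suppose that $\theta(M^0)\subset M^0+\m^jM$. Then the induced map $M^0/\m\to\gr^j_\m(M/M^0)$ commutes with $\delta$, so it vanishes by Lemma~\ref{lem:descent}. By induction on $j$, the module $M^0$ is stable under $\theta$ and $\gamma_i$.

All operators are trivial on $M^0/e=M/\mu$. Regard $M^0$ as an $S$-module through $\varphi$ and apply Lemma~\ref{lem:gamma}.
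\end{proof}

\begin{prop}\label{prop:ff}
Let $N_1,N_2$ be $\Gamma$-lattices. Every $S$-linear map $\varphi^*N_1[1/[p]]\to\varphi^*N_2[1/[p]]$ commuting with $\Gamma$ and the $\gamma_i$ is the pull-back of a unique equivariant map $N_1\to N_2$.
\end{prop}

\begin{proof}
Put $M=\mathrm{Hom}_S(N_1,N_2)$, and write the map as $\sum q^ax^b\otimes m_{a,b}$ with $m_{a,b}\in M[1/\mu]$. Invariance under $\gamma_0$ means $q^a\gamma_0(m)=m$ for each $m=m_{a,b}$. Let $m\ne0$. If its $\mu$-adic order is $j$, then $(1+p)^j=1$, so $m\in M$. Divide $m$ by a power of $p$ so that it is non-zero in $M/p$, and let $n$ be its $\mu$-adic order there. By Lemma~\ref{lem:gamma} and the congruence $\gamma_0(\mu)\equiv\mu\bmod(p,\mu^p)$, the operator $\gamma_0$ is trivial on $\mu^n(M/p)/\mu^{n+2}$. Hence $a=0$.

Now $\gamma_i(x^b\otimes m)=q^{b_i}x^b\otimes\gamma_i(m)$, so invariance under the $\gamma_i$ forces $b=0$.
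\end{proof}

\section{The \texorpdfstring{$\Gamma$}{Gamma}-action at a \texorpdfstring{$p$}{p}-th root of unity}\label{sec:root}

Here we use that $X$ is proper.

\begin{lemm}\label{lem:diff}
Let $N,N^*$ be canonical $q$-deformations of a connection $V$ which have the same images modulo $\mu^n$, $n\geq 1$. Then $N^*\equiv(1+\mu^nh)N\bmod\mu^{n+1}$ for a unique horizontal global section $h$ of $\mathcal End(V)\otimes_WK/W$.
\end{lemm}

\begin{proof}
Write $N_x^*=g_xN_x$ with $g_x=1+\mu^nh_x+\cdots$. The class of $h_x$ modulo $\End(V)$ is well defined. The element $g_x^{-1}\gamma_ig_x\gamma_i^{-1}=1+\mu^{n+1}\nabla_i(h_x)+\cdots$ preserves $N_x$, so this class is horizontal. The element $g_x^{-1}\varepsilon g_y\varepsilon^{-1}$ preserves $N_x\otimes B$, so $\varepsilon h_y\varepsilon^{-1}-h_x$ has coefficients in $D$. Restriction to the diagonal shows that the classes glue.
\end{proof}

From now until the end of \S\ref{sec:I}, let $V$ be as in Theorem~\ref{Main1}, and let $N$ be a canonical $q$-deformation of $V$. By stability, the horizontal endomorphisms of $V_k$ are scalars.

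\begin{prop}\label{prop:unique}
Every canonical $q$-deformation of $V$ is $\kappa N$ for some $\kappa\in1+\mu K[[\mu]]$. One of them is $\Gamma$-stable.
\end{prop}

\begin{proof}
By d\'evissage, the horizontal sections of $\mathcal End(V)\otimes K/W$ are scalars. The first claim follows from Lemma~\ref{lem:diff} by successive approximation.

By the Lang--Weil estimate, a chart $x$ has a $W(k')$-point with $\nu=[k':k]$ prime to $p$. Write $N_x=gV[[\mu]]$, evaluate $\det g$ at this point, and take the norm to $K[[\mu]]$. This gives a well defined class $c(N)$ in $(1+\mu K[[\mu]])/(1+\mu R)$, with $c(\kappa N)=\kappa^{r\nu}c(N)$. This group is uniquely $r\nu$-divisible, so exactly one canonical $q$-deformation has $c=1$. The group $\Gamma$ permutes the canonical $q$-deformations compatibly with $c$, so it fixes this one.
\end{proof}

\begin{lemm}\label{lem:scalar}
Let $\mathfrak a\subset R$ be an ideal. A family of $S$-linear endomorphisms of the $N_x/\mathfrak a$ which commute with the $\theta_i$ and agree over the rings $B/\mathfrak a$ is a scalar in $R/\mathfrak a$.
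\end{lemm}

\begin{proof}
By passing to the limit we may assume that $\mathfrak a$ has finite colength. Choose $\mathfrak a'\supset\mathfrak a$ with $\mathfrak a'/\mathfrak a\cong k$. By induction, after subtracting a scalar, the family vanishes modulo $\mathfrak a'$. By flatness over $R$, it is then a horizontal endomorphism of $V_k$, and so a scalar.
\end{proof}

Assume now that $N$ is $\Gamma$-stable. For an $R$-module $M$, put $\wh M=\varprojlim_n(M/[p]^n)[1/p]$. Put $L=K(\zeta_p)$ and $\tau=\log(q^p)\in\wh R$. Then $\wh R=L[[\tau]]$ and $\wh{S'}=A'_L[[\tau]]$, where $A'_L=A'\otimes_WL$. The element $\mu$ is a unit of $\wh R$. The automorphism $\gamma_0$ fixes $A'_L$, and $\gamma_0(\tau)=(1+p)\tau$. Let $N_x'$ be the module of Proposition~\ref{prop:descx}.

\begin{prop}\label{prop:dR}
There are $\alpha\in L^\times$ and $w\le r-1$ with the following property. On each chart, let $E$ be the $\alpha$-eigenspace of $\gamma_0$ in $\wh{N'}[1/\tau]$, and put $\Fil^jE=E\cap\tau^j\wh{N'}$. Then $\wh{N'}[1/\tau]=E((\tau))$, $\Fil^0E=E$, and
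\[
\wh{N'}=\sum_{j=0}^w\tau^{-j}\Fil^jE[[\tau]].
\]
\end{prop}

\begin{proof}
Let $\partial_i'$ be the derivation of $A'$ with $\partial'_i\varphi=\varphi\partial_i$, so that $\gamma_i=\exp(\tau\partial'_i)$ on $\wh{S'}$. By Proposition~\ref{prop:descx}, $\gamma_i$ is unipotent on $H=\wh{N'}/\tau$. Hence $\log\gamma_i$ converges on $\wh{N'}$. The operators $\nabla_i'=\tau^{-1}\log\gamma_i$ form an integrable connection on $\wh{N'}[1/\tau]$ over the $\partial_i'$, and they commute with $\gamma_0$ by~\eqref{rel}. We prove three claims.

\begin{claim*}
The characteristic polynomial of $\gamma_0$ on $H$ has coefficients in $L$.
\end{claim*}

Extend the $\partial'_i$ to an algebraic closure $\Omega$ of the fraction field of $A'_L$, and let $\eta\in\Omega$ be an eigenvalue. It occurs on only finitely many of the spaces $\tau^jH\otimes\Omega$. So the generalized $\eta$-eigenspace of $\gamma_0$ in $\wh{N'}\otimes\Omega((\tau))$ is non-zero and finite dimensional. It is stable under $\nabla_i'$, because
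\[
(\gamma_0-\eta)^{n+1}\nabla_i'=\nabla'_i(\gamma_0-\eta)^{n+1}+(n+1)\partial'_i(\eta)(\gamma_0-\eta)^n.
\]
On this space $\gamma_0$ is a horizontal endomorphism, so its trace is constant and $\partial_i'(\eta)=0$. The constants of $A'_L$ are $L$, which proves the claim.

Consider the eigenvalues on all charts. In each class modulo $(1+p)^\Z$ which occurs, select the eigenvalue $\eta$ such that the others are $\eta(1+p)^{-j}$ with $j>0$. The selected values are the roots of a polynomial $Q\in L[T]$. Let $E_x\subset\wh{N'_x}[1/\tau]$ be the part killed by a power of $Q(\gamma_0)$. Decompose the quotients $\tau^a\wh{N'_x}/\tau^b\wh{N'_x}$ under the pairwise coprime polynomials $Q((1+p)^{-j}T)$. This shows that $E_x$ is finite projective over $A'_L$, that $\wh{N'_x}[1/\tau]=E_x((\tau))$, and that $\wh{N'_x}=\sum_j\tau^{-j}\Fil^jE_x[[\tau]]$. The $\nabla'_i$ preserve $E_x$, and $\nabla_i'\Fil^j\subset\Fil^{j-1}$.

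\begin{claim*}
The operator $\gamma_0$ acts on all the $E_x$ by one scalar $\alpha\in L$.
\end{claim*}

Let $\Xi_x$ be the $\wh S$-linear automorphism of $\wh{N_x}[1/\tau]$ extending $\gamma_0|_{E_x}$. It commutes with the $\gamma_i$. It agrees with $\gamma_0$ on all elements killed by a power of $Q(\gamma_0)$, since these form $A\otimes_{A'}E_x$.

For a second chart $y$, put $\ell_i=\log(1+\varphi(\xi_i))\in\tau\wh B$, and define
\[
T(v)=\sum_n\nabla'^{\,n}(v)\otimes\frac{\ell^n}{n!}\in(N_x\otimes B)^{\wedge}[1/\tau]\qquad(v\in E_x).
\]
We have $\gamma_i^x(\ell_j)=\ell_j-\delta_{ij}\tau$ and $\gamma^x_i(v)=\exp(\tau\nabla_i')v$. So $T(v)$ is fixed by the $\gamma_i^x$, and it lies in $\wh{N_y}[1/\tau]$ by Lemma~\ref{lem:poinc}. Since $\gamma_0(\ell_i)=\ell_i$, the map $T$ commutes with $\gamma_0$. Therefore
\[
\Xi_yT(v)=\gamma_0T(v)=T(\gamma_0v)=\Xi_xT(v).
\]
As $T(v)\equiv v\bmod\tau E_x\otimes\wh B$, the $T(v)$ generate $(N_x\otimes B)^\wedge[1/\tau]$. Hence $\Xi_x=\Xi_y$ over $\wh B[1/\tau]$. Choose $c$ such that $\tau^c\Xi_x$ preserves $\wh{N_x}$ for all $x$. Modulo each $\tau^n$ we can clear the powers of $p$ and apply Lemma~\ref{lem:scalar} with $\mathfrak a=([p]^n)$. Thus the $\Xi_x$ are one scalar in $L((\tau))$. It preserves $E_x$, so it lies in $L$.

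It follows that $H_x=\bigoplus_j\tau^{-j}\gr^jE_x$, where $\gamma_0$ acts on the $j$-th summand by $\alpha(1+p)^{-j}$. Call $j$ a weight on $x$ if this summand is non-zero.

\begin{claim*}
The weights are the same on all charts, and they form an interval.
\end{claim*}

Put $\vartheta_i=\log\gamma_i\bmod\tau$; it lowers the weight by one. For $v\in\Fil^jE_x$, let $h\in H_x$ be the class of $\tau^{-j}v$. The element $\tau^{-j}T(v)$ lies in $\wh{N_y}$, has eigenvalue $\alpha(1+p)^{-j}$, and reduces modulo $\tau$ to $\exp(\sum\vartheta_i\ell_i/\tau)h$. These reductions generate $(N_x\otimes B)^\wedge/\tau$. Consequently, if $G\in L[T]$ and $G(\gamma_0)$ commutes with the $\vartheta_i$ on $H_x$, then the linear endomorphisms $G(\gamma_0)$ of $\wh{N_x}/\tau$ and $\wh{N_y}/\tau$ agree over $\wh B/\tau$.

Take for $G$ the minimal polynomial of $\gamma_0$ on $H_x$. Any two charts meet, so the weights on $y$ are among those on $x$, and conversely. If there were a gap, take $G$ equal to $1$ on the eigenvalues of weight above the gap and to $0$ on the others. This gives a non-scalar global endomorphism, contrary to Lemma~\ref{lem:scalar}.

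The smallest weight is $0$ by the choice of $Q$, so the weights are $0,\dots,w$ with $w\le r-1$.
\end{proof}

\section{Proof of the main theorems I}\label{sec:I}

In this section, we construct one step of a Frobenius chain.

\begin{theo}\label{theo:step}
Let $V$ be as in Theorem~\ref{Main1}, and assume that it has a canonical $q$-deformation. Then $V\cong\Phi(V_1)$ for a filtered connection $V_1$ which has nilpotent residues, stable reduction, and a canonical $q$-deformation.
\end{theo}

\begin{proof}
By Proposition~\ref{prop:unique}, we may take $N$ to be $\Gamma$-stable. Steps 2 and 3 take place on one chart.

\emph{Step 1: normalization.} Let $\varpi$ be the average of the $\sigma_l([p])$, $l\in\Delta$. Then $\varpi\in[p](1+\mu R)$. The element $z=\varpi-p$ is $\Delta$-invariant, vanishes at $\mu=0$, and has order $p-1$ modulo $p$. So it is a unit times $\mu^{p-1}$, and $R_0=R^\Delta=W[[z]]$. The element $u=\gamma_0(\varpi)/\varpi-1$ of $R_0$ vanishes at $z=0$ and is congruent to $p$ modulo $\varpi$. Hence $u\in zR_0^\times$.

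If $\Delta$ acts semilinearly on a $\mu$-torsion free $R$-module $Y$, trivially modulo $\mu$, then $Y=R\otimes_{R_0}Y^\Delta$. To see this, divide eigenvectors by a generator of $\mu R$ which is an eigenvector of $\Delta$. In particular $M=(N')^\Delta$ is projective over $A'[[z]]$, and $\gamma_0$ is trivial on $M/z$. So we have the $A'$-linear operator
\[
\Theta=(\gamma_0-1)/u
\]
on $M$. It satisfies $\Theta(\varpi m)=\varpi(\Theta+\gamma_0)m$.

The trace of $\gamma_0$ on $M/\varpi$ lies in $r+pA'$. By Proposition~\ref{prop:dR}, it is $\alpha$ times an element of $r+p\Z_p$. As $p\nmid r$, we get $\alpha\in1+pW$. Choose $c\in W$ with $1-cp=\alpha^{-1}$. There is a unique $\kappa\in1+\mu K[[\mu]]$ with $\gamma_0(\kappa)=(1+cz)\kappa$, and it is $\Delta$-invariant. Replacing $N$ by $\kappa N$, we may assume that $\alpha=1$.

\emph{Step 2: modification along $[p]=0$, and descent.} For $0\le j\le w$, put
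\[
N^{(j)}=N'\cap\tau^{-j}E[[\tau]],\qquad M^{(j)}=(N^{(j)})^\Delta .
\]
The module $N^{(j)}$ contains $[p]^wN'$ and is stable under $\Gamma$ and the $\gamma_i$. Its completion is $\wh{N'}\cap\tau^{-j}E[[\tau]]$. Since $\mu$ is a unit of $\wh R$, the module $N^{(j)}/\mu$ injects into $N'/\mu$. Hence $N^{(j)}=R\otimes M^{(j)}$, and $\Theta$ acts on $M^{(j)}$.

We show by descending induction that $M^{(j)}$ is projective over $A'[[z]]$. This holds for $M^{(w)}=M$. Assume it for some $j\ge1$. Then $M^{(j)}/\varpi$ is $p$-torsion free. By Proposition~\ref{prop:dR}, it is killed by
\[
\prod_{i=0}^j(\Theta-c_i),\qquad c_i=\frac{(1+p)^{-i}-1}{p}\equiv-i\bmod p.
\]
The $c_i$ are distinct modulo $p$, so $M^{(j)}/\varpi$ is the direct sum of its eigenspaces, and these are projective over $A'$. The kernel of the projection from $M^{(j)}$ to the $c_j$-eigenspace is $M^{(j-1)}$. The target has projective dimension at most one over $A'[[z]]$, so this kernel is projective.

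The module $N^{(0)}/[p]$ is therefore $p$-torsion free, and it embeds in $E[[\tau]]/\tau=E$. There $\gamma_0,\dots,\gamma_d$ act trivially. They also act trivially on $N^{(0)}/\mu$, and hence on $N^{(0)}/e$. Proposition~\ref{prop:descq} gives a connection $V_1$ on the chart and a $\Gamma$-lattice $N_1$ for it with $N^{(0)}=S'\otimes_{\varphi,S}N_1$. Thus
\[
\varphi^*N_1\subset N\subset[p]^{-w}\varphi^*N_1 .
\]
By the uniqueness in Lemma~\ref{lem:gamma}, these inclusions are induced by an isomorphism of connections $\varphi^*V_1[1/p]\cong V[1/p]$.

\emph{Step 3: the filtration.} Regard $V_1$ as an $A'$-module through $\varphi$. Choose a $\Delta$-invariant section of $N_1\to V_1$, and let $s\colon V_1\to M^{(0)}$ be the resulting map. By Lemma~\ref{lem:gamma}, $\gamma_0s\equiv s\bmod e^{p-1}$. As $w\le p-2$, we obtain
\[
\varpi^{-w}M^{(0)}/M^{(0)}=V_1\otimes_W(\varpi^{-w}R_0/R_0),
\]
with $\Theta$ acting on the second factor only. On that factor $\Theta$ is triangular with eigenvalues $c_1,\dots,c_w$. So it has a $W$-basis of eigenvectors $\epsilon_j=\varpi^{-j}+(\text{lower order poles})$. The submodule $M/M^{(0)}$ is $\Theta$-stable, and therefore
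\[
M/M^{(0)}=\bigoplus_{j=1}^w\Fil^jV_1\otimes\epsilon_j
\]
for certain submodules $\Fil^jV_1\subset V_1$. Stability under multiplication by $\varpi$ gives $\Fil^j\subset\Fil^{j-1}$. With $\Fil^0=V_1$, we conclude that
\begin{equation}\label{Nprime}
N'=\sum_{j=0}^w[p]^{-j}S'\,s(\Fil^jV_1).
\end{equation}

The inclusion $M\to\varpi^{-w}M^{(0)}$ is a map of projective $A'[[z]]$-modules whose cokernel is killed by $\varpi^w$. So it remains injective modulo every maximal ideal of $A'$. Its cokernel $\bigoplus_jV_1/\Fil^j$ is thus projective over $A'$, and the $\Fil^j$ are subbundles.

Let $v\in\Fil^jV_1$ with $j\geq2$. The element $(\gamma_i-1)([p]^{-j}s(v))$ lies in $N'$. It has a pole of order at most $j-1$, with leading coefficient $\mu\nabla_i(v)\in V_1\otimes R/[p]$. By~\eqref{Nprime} this coefficient lies in $\Fil^{j-1}\otimes R/[p]$, so $\nabla_i(v)\in\Fil^{j-1}$. Hence $V_1$ is a filtered connection. Now~\eqref{Nprime} says that $N=\Psi(N_1)$, and reduction modulo $\mu$ gives $V=\Phi(V_1)$.

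\emph{Step 4: gluing.} We have obtained $V_{1,x}$ and $N_{1,x}$ on each chart $x$. By Lemma~\ref{lem:nil}, $V_{1,x}$ is quasi-nilpotent. On the intersection with a chart $y$, Lemma~\ref{lem:poinc} gives a $\Gamma$-lattice $N^*$ for $V_{1,x}$, in the coordinates $y$, which is compatible with $N_{1,x}$. By Lemma~\ref{lem:psi}, $\Psi(N^*)$ is compatible with $\Psi(N_{1,x})=N_x$. Hence
\[
\Psi(N^*)=N_y=\Psi(N_{1,y}).
\]
By Proposition~\ref{prop:ff}, this equality comes from a unique equivariant isomorphism $N^*\cong N_{1,y}$. By Lemma~\ref{lem:gamma}, the latter is induced by an isomorphism of connections $V_{1,x}\cong V_{1,y}$. It respects the filtrations, since they can be recovered from $\Psi$. Its Frobenius pull-back is the identity of $V[1/p]$, so these isomorphisms satisfy the cocycle condition.

We obtain a filtered connection $V_1$ on $X$ with $\Phi(V_1)=V$, and $(N_{1,x})$ is a canonical $q$-deformation of it. Its residues are nilpotent, because those of $V$ are $p$ times their pull-backs. Its reduction is stable by Lemma~\ref{lem:stable}~(i).
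\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
Repeated use of Theorem~\ref{theo:step} gives (i)$\Rightarrow$(ii). Proposition~\ref{prop:construct} gives (ii)$\Rightarrow$(i). The remaining assertions are Propositions~\ref{prop:chain} and~\ref{prop:unique}.
\end{proof}

\section{Proof of the main theorems II}\label{sec:II}

\begin{proof}[Proof of Theorem~\ref{Main2}]
We begin with the last assertion. Let $V'$ be pro-periodic with trivial determinant and $V'_k\cong V_k$. Assume that $V\cong V'$ on $X_m$. By Lemma~\ref{lem:stable}~(ii), this isomorphism is filtered.

The graded Higgs bundles $\gr V$ and $\gr V'$ on $X_{m+1}$ are two liftings of one object. Their difference is a class in $\mathbb H^1$ of the graded Higgs complex of $\mathcal End(V_k)$. The trace part of this class vanishes because the determinants are trivial and $p\nmid r$. The trace free part vanishes by rigidity. Hence the graded isomorphism lifts to $X_{m+1}$.

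Lift it locally to filtered isomorphisms $V\to V'$ extending the given one on $X_m$. Two such lifts differ by $p^m\Fil^1\mathcal End$. Each is horizontal up to $p^m\Fil^0\mathcal End\otimes\Omega^1(\log Z)$. By~\eqref{divided}, they induce one and the same isomorphism $\widetilde V\cong\widetilde{V'}$ on $X_{m+1}$, which respects all the operators~\eqref{divided} (cf.~\cite[\S4]{LSZ}). Thus $\Phi(V)\cong\Phi(V')$ on $X_{m+1}$. Both $V$ and $V'$ are periodic points of $\Phi$ there, so further iteration gives $V\cong V'$ on $X_{m+1}$. The sets of isomorphisms on the $X_m$ are finite and non-empty, so $V\cong V'$.

Now take a chain for $V$, and choose $f$ with $V_f\cong V$ modulo $p$. The connection $V_f$ is pro-periodic, and $\Phi^f(V_f)=V$. So on each $X_m$ it is an iterate of $V$ under $\Phi$, and its determinant is trivial. By the above, $V_f\cong V$. Proposition~\ref{prop:construct}, applied to the resulting periodic chain, gives $N=\Psi^f(N)$. This proves the assertion on $N$, because $[p^f]=\prod_{i<f}\varphi^i([p])$.
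\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oper}]
The proper saturated graded Higgs subsheaves of $\gr V_k$ are the sums $\bigoplus_{j\le i}\gr^j$, and they have negative degree. So $\gr V_k$ and $V_k$ are stable. The complex defining rigidity is the isomorphism $\mathcal O^r/\mathcal O\to\mathcal O^{r-1}$ given by successive differences. Theorems~\ref{Main1} and~\ref{Main2} therefore apply. Finiteness follows from the last assertion of Theorem~\ref{Main2} and Lemma~\ref{lem:stable}~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main3}]
After enlarging $n$, we may assume that $V$ is the direct sum of its irreducible summands over $\mathcal O$, and that at every prime of $\mathcal O$ the following hold: $p$ exceeds the rank of $V$, every horizontal endomorphism of $V_k$ lifts to $V$, and every summand has stable reduction. The second condition is generic base change. For the third, Grothendieck's boundedness lemma shows that the destabilizing horizontal quotients are parametrized by an $\mathcal O$-scheme of finite type, and its generic fiber is empty.

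Let $N$ be a canonical $q$-deformation at one prime. Let $a$ be the involution of $V$ which is $1$ on one summand and $-1$ on the others. Suppose that $aN\equiv N\bmod\mu^s$. By Lemma~\ref{lem:diff}, $aN\equiv(1+\mu^sh)N\bmod\mu^{s+1}$, and $a^2=1$ gives $aha=-h$. By the second condition, $h$ lifts to a horizontal endomorphism $\tilde h$ of $V[1/p]$ with $a\tilde ha=-\tilde h$. Then $(1+\mu^s\tilde h/2)N$ is a canonical $q$-deformation which is $a$-stable modulo $\mu^{s+1}$. In the limit we get an $a$-stable one, whose invariant part is a canonical $q$-deformation of the chosen summand. By Theorem~\ref{Main1}, every summand is pro-periodic, and hence so is $V$.

Conversely, let $V$ be pro-periodic at every prime $v$ of $\mathcal O$. Its reductions are semistable. By Propositions~\ref{prop:chain} and~\ref{prop:construct}, it has a canonical $q$-deformation $N_v$ at $v$, constant modulo $\mu^{p-1}$. On each chart, suppose that a polynomial $g\in1+\mu\End(V_F)[\mu]$ defines all the $N_v$ modulo $\mu^s$. Its error modulo $\mu^{s+1}$ at $v$ is an element of $\End(V)\otimes F_v/\mathcal O_v$. This error is zero when $g$ is integral at $v$ and $p>s+1$, hence for almost all $v$. Since $F/\mathcal O=\bigoplus_vF_v/\mathcal O_v$, one change of the coefficient of $\mu^s$ removes all the errors. The limit over $s$ is the required $g_x$.
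\end{proof}

\section{A further topic}\label{sec:further}

Theorem~\ref{Main1} applies to prismatic crystals which have no Frobenius structure. Let $Z=\emptyset$, and let $\mathcal E$ be a crystal in vector bundles on the absolute prismatic site of $X$~\cite{BS}. We regard $(S,[p])$, $(B,[p])$ and their quotients $(A,p)$, $(D,p)$ as objects of this site, with structure maps induced by $\varphi$. The values of $\mathcal E$ on the last two define a connection $V$ on $X$, the de Rham realization of $\mathcal E$.

\begin{cor}
If $\mathcal E$ has rank $<p$ and $V_k$ is stable, then $V$ is pro-periodic. In particular, $V/p^m$ is a summand of a Fontaine--Faltings module for every $m$.
\end{cor}

\begin{proof}
The group $\Gamma$ acts on $N_x=\mathcal E(S,[p])$, trivially modulo $\mu$. By Lemma~\ref{lem:gamma}, $N_x$ is a lattice for $V$. The crystal isomorphism $N_y\otimes B\cong N_x\otimes B$ is $\Gamma$-equivariant, and $(D_\Q)^\Gamma=D[1/p]$. So it equals its reduction modulo $\mu$, which is $\varepsilon$. Thus $(N_x)$ is a canonical $q$-deformation.
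\end{proof}

We end with an example showing that pro-periodicity is the correct condition. Let $X$ be an elliptic curve over $\Z_p$ with ordinary reduction. By the logarithm, connections of rank one which are trivial modulo $p$ correspond to classes $c\in pH^1_{\mathrm{dR}}(X/\Z_p)$, and $\Phi$ acts on them by the crystalline Frobenius. Such a connection is pro-periodic exactly when $c$ lies in the unit root part. It is periodic only when $c=0$, since the unit root is not a root of unity. All these connections have zero $p$-curvature. By Theorem~\ref{Main1}, those which have a canonical $q$-deformation are precisely the ones on Dwork's unit root line.

\end{document}
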